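\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\ca}{\mathcal}
\newcommand{\on}{\operatorname}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Oh}{\mathcal{O}_\hbar}
\newcommand{\hb}{[[\hbar]]}
\newcommand{\eps}{\epsilon}
\newcommand{\om}{\omega}
\renewcommand{\d}{\mathrm{d}}

\begin{document}

\title{The Duflo map for quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be any connected Poisson--Lie group, and $\Oh(K)$ its
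Etingof--Kazhdan quantization with respect to an even associator. We prove
that the center of $\Oh(K)$ is isomorphic, as an algebra, to the algebra of
Casimir functions on $K$. More generally, after inverting $\hbar$ the
Hochschild cohomology ring of $\Oh(K)$ is isomorphic to the Poisson cohomology
ring of $K$. The isomorphism involves a correction factor which we give in
closed form. It is the image of the fourth root of the Jacobian of the
exponential map of the Drinfeld double, under the quantization map into the
non-commutative Weil algebra of the double. For linear Poisson structures this
factor is Duflo's.
\end{abstract}

\maketitle

\section{Introduction}
Let $K$ be a connected Poisson--Lie group, with Poisson structure $\pi$. By
the work of Etingof and Kazhdan \cite{EK,EK2}, the choice of an associator
determines a quantum group $\Oh(K)$, deforming the algebra of functions on
$K$. The simplest example is the dual $K=\g^*$ of a Lie algebra, whose
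quantization is the enveloping algebra $U(\g)$. In this case Duflo's theorem
\cite{Du} identifies the center of the quantization with the algebra
$S(\g)^\g$ of Casimir functions. It extends to a ring isomorphism between
Poisson and Hochschild cohomology \cite{Ko,PT}.

Does Duflo's theorem hold for every quantum group? For the dual of a
factorizable Lie bialgebra the center was described by Drinfeld \cite{Dr3} and
Reshetikhin--Semenov-Tian-Shansky \cite{RS}. For the dual of a coboundary Lie
bialgebra, the formal Poisson structure is linearizable by
Enriquez--Halbout \cite{EH}. The Hochschild homology of the standard quantum
groups was computed by Feng--Tsygan \cite{FT}. For general $K$ one can apply
Kontsevich's theorem on cup products \cite{Ko,MT}, but it compares $\Oh(K)$
with a formal Poisson structure $\hbar\pi+\hbar^2\pi_1+\ldots$ whose higher
terms are unknown. To our knowledge, the question has remained open in general.

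In this paper we answer it affirmatively, for all $K$ and all even
associators. To put the isomorphism in closed form we use the work of Alekseev and Meinrenken
\cite{AM1,AM2}. For a Lie algebra $\dd$ with an invariant scalar product, they
construct a quantization map
$$ \Q:\ S(\dd)\otimes\wedge\dd\to U(\dd)\otimes\on{Cl}(\dd) $$
from the Weil algebra to the non-commutative Weil algebra, and explain Duflo's
theorem by showing that $\Q$ respects products up to an equivariant homotopy.
The Lie algebra of $K$ need not have an invariant scalar product, but its
Drinfeld double $\dd$ always does. Let $j$ be the Jacobian of the exponential
map of $\dd$, and $j_\hbar(x)=j(\hbar x)$. We define the \emph{Duflo element}
$$ \om=\on{const}\cdot\,\Q(j_\hbar^{1/4})\in U(\dd)\hb. $$
It acts on functions on $K$ through the dressing action. If $K=\g^*$ it
becomes Duflo's operator $j_\g^{1/2}(\hbar\partial)$.

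The homotopy of \cite{AM1} and the wheels formula of Bar-Natan, Le and Thurston
\cite{BLT} show that $\om^2$ measures the failure of the usual duality of
$\dd$-modules to be a duality in Drinfeld's braided category. It follows that
$\om$ corrects the product on the dual of any coalgebra in this category. Our
first main result (Theorem \ref{Center}) is that
$$ \on{Duf}=u\,\om:\ \on{Cas}(K)\hb\to Z(\Oh(K)) $$
is an algebra isomorphism from the Casimir functions onto the center. Here
$u=S(J^1)J^2$ is obtained from the Etingof--Kazhdan twist $J$. The second
(Theorem \ref{Hochschild}) extends this map to a homomorphism of graded
algebras
$$ H_\pi(K)\hb\to HH(\Oh(K)) $$
which becomes an isomorphism when $\hbar$ is inverted. For the variant of the
quantization due to Li-Bland and \v{S}evera \cite{LS} the factor $u$ is not
needed, and the Duflo map is $\om$ itself (Theorem \ref{Second}).

The identity for $\om$ on which these results rest is, in knot theory, the
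doubling formula of Le and Murakami \cite{LM}. For Lie algebras, Duflo's
theorem was first deduced from associators by Alekseev and Torossian \cite{AT},
by way of the Kashiwara--Vergne equations. We make no claim for associators
that are not even, and we do not prove that $\Oh(K)$ is equivalent to
Kontsevich's star product for $\hbar\pi$.

\section{Review of the Weil algebra and of quantum groups}
In this section we collect the results that will be used. We work over $\R$.
Modules over $\R\hb$ are topologically free, and their tensor products are
$\hbar$-adically completed. We sum over repeated indices, and write tensors as
$J=J^1\otimes J^2$ with the summation understood.

\subsection{The quantization map}
Let $\dd$ be a finite-dimensional Lie algebra with a non-degenerate invariant
symmetric bilinear form, used to identify $\dd\cong\dd^*$. Let $E_a,E^a$ be
dual bases and $t=E_a\otimes E^a$. We denote by $\Delta,\eps,S$ the coproduct,
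counit and antipode of $U(\dd)$, and put
$$ j(x)=\det\Big(\frac{\sinh(\on{ad}_x/2)}{\on{ad}_x/2}\Big). $$
The Weil algebras $W=S(\dd)\otimes\wedge\dd$ and
$\ca{W}=U(\dd)\otimes\on{Cl}(\dd)$ carry contractions $\iota_a$, Lie
derivatives $L_a$ and a differential $\d$. Their horizontal subalgebras (the
joint kernels of the $\iota_a$) are $S(\dd)$ and $U(\dd)$, and are purely
even. If $y^a$ are the odd generators of $W$, then $\iota_by^a=\delta^a_b$ and
$\d q=y^aL_aq$ for $q\in S(\dd)$.

\begin{theorem}[Alekseev--Meinrenken]\label{AM}
There is a linear isomorphism $\Q:W\to\ca{W}$ intertwining $\iota_a,L_a,\d$,
whose restriction to $S(\dd)$ is $\on{sym}\circ j^{1/2}(\partial)$, where
$\on{sym}$ is the symmetrization map. There is an odd linear map
$h:W\otimes W\to\ca{W}$, super-commuting with all $\iota_a$ and $L_a$, such
that
$$ \Q(w)\Q(w')-\Q(ww')=(\d h+h\d)(w\otimes w'). $$
\end{theorem}
This is proved in \cite{AM1} for compact Lie algebras and in \cite{AM2} in
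general.

\subsection{Associators}
Fix an even Lie associator $\Phi(X,Y)$. Thus $\Phi$ solves Drinfeld's pentagon
and hexagon equations, and $\log\Phi$ is a Lie series with terms of even
degree only. Such associators exist over $\mathbb{Q}$ \cite{Dr2}. We write
$\Phi=\Phi(\hbar t_{12},\hbar t_{23})\in U(\dd)^{\otimes3}\hb$. The
anti-automorphism $S^{\otimes3}$ fixes the $t_{ij}$, so it changes the sign of
Lie words of even length in them. Hence
\begin{equation}\label{Even}
S^{\otimes 3}(\Phi)=\Phi^{-1}.
\end{equation}
The $\dd$-modules over $\R\hb$ form a braided monoidal category $\ca{C}$. The
associativity constraint
$(V_1\otimes V_2)\otimes V_3\to V_1\otimes(V_2\otimes V_3)$ is the action of
$\Phi$, and the braiding is $c=\on{flip}\circ e^{\hbar t/2}$. As usual, we omit
associativity constraints when composing morphisms in $\ca{C}$.

The invariant element
$$ \kappa=\Phi^1S(\Phi^2)\Phi^3\in U(\dd)\hb $$
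is central, with $\eps(\kappa)=1$. Its inverse is the Kontsevich integral of
the unknot, evaluated on $\dd$. Put $j_\hbar(x)=j(\hbar x)$, so that all powers
of $j_\hbar$ lie in $S(\dd)^\dd\hb$.

\begin{theorem}[Wheels formula \cite{BLT}]\label{Wheels}
$\kappa^{-1}=\on{sym}(j_\hbar^{1/2})$.
\end{theorem}

\subsection{Poisson--Lie groups}
Let $K$ be a connected Poisson--Lie group with Lie algebra $\kk$. Put
$\lf=\kk^*$, and let $\dd=\kk\oplus\lf$ be the Drinfeld double. For dual bases
$e_i\in\kk$, $e^i\in\lf$ we have $t=r+r_{21}$ with $r=e_i\otimes e^i$.

The double acts by derivations on $L=C^\infty(K)$. The $e_i$ act by the
generating vector fields for left multiplication, which form a frame. The
$e^i$ act by the dressing vector fields, which vanish at the group unit $e$.
We fix signs so that the Poisson bracket is
\begin{equation}\label{Bracket}
\{a,b\}=(e_ia)(e^ib).
\end{equation}
Thus the algebra of Casimir functions is $\on{Cas}(K)=L^\lf$. More generally,
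the frame identifies the Poisson complex of $K$ with the Chevalley--Eilenberg
complex $C(\lf,L)$, so that $H_\pi(K)=H(\lf,L)$ as graded algebras
\cite{LW,Lu}.

Let $m$ be the product of $L$. Skew-symmetry of \eqref{Bracket} says that
$m\circ t=0$. Therefore $m\circ c=m$, and the triple product absorbs $\Phi$.
That is, $L\hb$ is a commutative algebra in $\ca{C}$.

\subsection{The Etingof--Kazhdan quantization}\label{EKSection}
Let
$$ M_+=(U(\dd)/U(\dd)\kk)\hb,\qquad M_-=(U(\dd)/U(\dd)\lf)\hb, $$
with generators $1_\pm$. These are cocommutative coalgebras in $\ca{C}$, with
coproducts $\Delta_\pm(1_\pm)=1_\pm\otimes1_\pm$ and counits $\eps_\pm$. The
module $M_+\otimes M_-$ is free on $1_+\otimes1_-$, so that
$F(V)=\on{Hom}_\dd(M_+\otimes M_-,V)$ is identified with $V$. It is a coalgebra
in $\ca{C}$, with coproduct $(1\otimes c\otimes1)(\Delta_+\otimes\Delta_-)$.
We need the following results from Part I of \cite{EK}.

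\begin{enumerate}
\item[(a)] This coproduct makes $F$ a monoidal functor. The isomorphism
$F(V)\otimes F(V')\to F(V\otimes V')$ is the action of an element
$J=1+\frac\hbar2r+O(\hbar^2)$ of $U(\dd)^{\otimes2}\hb$. The algebra
$U(\dd)\hb$ is a quasi-triangular Hopf algebra $U_\hbar(\dd)$, with
$$ \Delta_\hbar=J^{-1}\Delta(\cdot)J,\qquad
R=J_{21}^{-1}e^{\hbar t/2}J=1+\hbar r+O(\hbar^2). $$
\item[(b)] The operators $v\mapsto v\circ(x\otimes1)\circ(1\otimes\Delta_-)$ on
$F(V)$, for $x\in F(M_+)$, form a Hopf subalgebra $U_\hbar(\lf)$ deforming
$U(\lf)\subset U(\dd)$. Symmetrically one obtains a Hopf subalgebra
$U_\hbar(\kk)$, which is the quantization of the Lie bialgebra $\kk$.
\item[(c)] $R\in U_\hbar(\kk)\otimes U_\hbar(\lf)$.
\end{enumerate}

\begin{lemma}\label{Invariants}
If $a,b$ are $\lf$-invariant vectors in $\dd$-modules, then
$J(a\otimes b)=a\otimes b$, and $ya=\eps(y)a$ for $y\in U_\hbar(\lf)$.
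\end{lemma}
\begin{proof}
As elements of $F$, such vectors factor through the morphism of coalgebras
$\eps_+\otimes1:M_+\otimes M_-\to M_-$. This gives the first claim. For
$x\in F(M_+)$, the morphism $\eps_+\circ x$ is a scalar multiple of
$\eps_+\otimes\eps_-$, and the operator in (b) multiplies $a$ by this scalar.
Taking the trivial module shows that the scalar is the counit.
\end{proof}

By the Lemma, the linear isomorphism $U_\hbar(\kk)\to M_-$, $y\mapsto y1_-$,
takes $\Delta_\hbar$ to $J^{-1}\circ\Delta_-$. On the other hand, $M_-$ is the
space of distributions on $K$ supported at $e$. Dualizing, we arrive at the
following formula for the quantized function algebra (cf. \cite{EK2}).

\begin{definition}
Let $\bar J=S(J^2)\otimes S(J^1)$. The \emph{quantum group} $\Oh(K)$ is the
space $L\hb$ with product
$$ a\star b=m\big(\bar J^{-1}(a\otimes b)\big). $$
\end{definition}

On Taylor series at $e$, this product is the transpose of the opposite
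coproduct of $U_\hbar(\kk)$. The order of the factors is chosen so that
$a\star b-b\star a=\hbar\{a,b\}+O(\hbar^2)$. Associativity on all of $L\hb$
will also follow from Proposition \ref{Iso}.

\section{The Duflo element}
In this section $\dd$ is any Lie algebra with a non-degenerate invariant
symmetric bilinear form.

\subsection{A square root}
We begin by drawing two consequences from the homotopy $h$.

\begin{proposition}\label{Mult}
Let $p\in S(\dd)^\dd$ and $q\in S(\dd)$. Then $\Q(p)\Q(q)-\Q(pq)$ is
annihilated by $\eps$. It is zero if $q$ is invariant.
\end{proposition}
\begin{proof}
For $q'\in S(\dd)$ the element $h(p\otimes q')$ is horizontal and odd, hence
zero. It follows that $B^a(q')=h(p\otimes y^aq')$ is horizontal, that is,
$B^a(q')\in U(\dd)$. Since $\d p=0$, Theorem \ref{AM} gives
$$ \Q(p)\Q(q)-\Q(pq)=h(p\otimes\d q)=B^a(L_aq). $$
This vanishes for invariant $q$. In general it equals $L_aB^a(q)$, because $h$
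is equivariant and $L_ay^a=0$ by unimodularity of $\dd$. But
$\eps\circ L_a=0$.
\end{proof}

\begin{definition}
The \emph{Duflo element} of $\dd$ is
$$ \om=\frac{\Q(j_\hbar^{1/4})}{\eps(\Q(j_\hbar^{1/4}))}\in U(\dd)\hb. $$
\end{definition}
It is central, and $\om\equiv1$ modulo $\hbar$. Since $j$ is an even function,
$S(\om)=\om$.

\begin{proposition}\label{Square}
$\om^2=\kappa^{-1}$.
\end{proposition}
\begin{proof}
Let $\langle f,q\rangle=(f(\partial)q)(0)$, so that
$\eps(\Q(q))=\langle j^{1/2},q\rangle$. For invariant $p$ and all $q$,
Proposition \ref{Mult} shows
$$ \langle p(\partial)j^{1/2},q\rangle=\langle j^{1/2},pq\rangle
=\langle j^{1/2},p\rangle\,\langle j^{1/2},q\rangle. $$
Thus $j^{1/2}$ is an eigenfunction of $p(\partial)$. (This fact also appears in
\cite{BLT}.) If $p$ is homogeneous of degree $k$, then $j_\hbar^{1/2}$ is an
eigenfunction as well, with eigenvalue divisible by $\hbar^k$. Summing over the
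homogeneous components of $j^{1/2}$, we see that
$j^{1/2}(\partial)j_\hbar^{1/2}$ is a scalar multiple of $j_\hbar^{1/2}$. By
Proposition \ref{Mult} and Theorem \ref{Wheels},
$$ \Q(j_\hbar^{1/4})^2=\Q(j_\hbar^{1/2})
=\on{const}\cdot\on{sym}(j_\hbar^{1/2})=\on{const}\cdot\kappa^{-1}. $$
The constant is determined by applying $\eps$.
\end{proof}

\subsection{Nested duals}
For a finite-dimensional $\dd$-module $V$, let $i_V:1\to V\otimes V^*$ and
$e_V:V^*\otimes V\to1$ be the usual maps. Composing them in $\ca{C}$, we find
\begin{equation}\label{Zigzag}
(1\otimes e_V)(i_V\otimes1)=\kappa|_V.
\end{equation}
We identify $(V\otimes V')^*=V'^*\otimes V^*$. There are now two ways of
pairing $V\otimes V'$ with its dual. One may use $i_{V\otimes V'}$ and
$e_{V\otimes V'}$, or the composites in $\ca{C}$
$$ I_{V,V'}=(1\otimes i_{V'}\otimes1)\,i_V,\qquad
E_{V,V'}=e_{V'}\,(1\otimes e_V\otimes1). $$
As in the last section of \cite{AM1}, we compare the two by studying their
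ratio. It is given by the invariant element
$$ \N=S(\Phi^3)\otimes\Phi^1S(\Phi^2)\in U(\dd)^{\otimes2}\hb, $$
a form of Drinfeld's twist from \cite{Dr1}.

\begin{lemma}\label{Nest}
Let $b\in V_1\otimes V_4$ and $a\in V_2\otimes V_3$ be invariant vectors,
viewed as morphisms from $1$. Then
$$ (1\otimes a\otimes1)\,b=\N_{12}\,(b_{14}\,a_{23})
\ \in(V_1\otimes V_2)\otimes(V_3\otimes V_4). $$
In particular $I_{V,V'}=(\N\otimes1)\,i_{V\otimes V'}$. Furthermore,
$E_{V,V'}=e_{V\otimes V'}\,(1\otimes\N_{21})$.
\end{lemma}
\begin{proof}
We first observe that $\Phi$ fixes all invariant vectors in a triple tensor
product. Indeed, on such vectors $2t_{12}=C_3-C_1-C_2$, where $C=E_aE^a$ is the
Casimir element. Hence $t_{12}$ and $t_{23}$ commute on the subspace of
invariants, and $\log\Phi$ vanishes there. Similarly $\Phi$ fixes all invariant
linear forms.

Put $v=b_{14}a_{23}$. The left hand side is
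$\Phi_{1,2,34}^{-1}\Phi_{2,3,4}\,v=\Phi_{2,3,4}\,v$. For $x\in U(\dd)$ we have
$x_4v=S(x)_1v$ and $x_3v=S(x)_2v$. This turns $\Phi_{2,3,4}\,v$ into
$\N_{12}v$.

In the same way, $E_{V,V'}$ is the usual pairing composed with
$\Phi^{-1}_{2,3,4}$. By \eqref{Even}, its value on
$\phi'\otimes\phi\otimes v\otimes v'$ is
$$ \langle S(\Phi^1)\phi,S(\Phi^2)v\rangle\,\langle\phi',S(\Phi^3)v'\rangle
=\langle\phi'\otimes\phi,\N_{21}(v\otimes v')\rangle. \qedhere $$
\end{proof}

The following Theorem shows that $\N$ is the coboundary of the Duflo element.
With $\kappa^{-1/2}$ in place of $\om$ it is equivalent to the doubling formula
of \cite{LM}. We give a direct proof.

\begin{theorem}\label{Doubling}
$\N=\N_{21}=\Delta(\om)\,(\om\otimes\om)^{-1}$.
\end{theorem}
\begin{proof}
Finite-dimensional modules separate the elements of $U(\dd)$
\cite[Theorem 2.5.7]{Di}. We may therefore test identities on $V\otimes V'$,
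with $V,V'$ finite-dimensional. Note that $\N$, being invariant, commutes with
$\Delta(U(\dd))$, and hence with $2t=\Delta(C)-C_1-C_2$.

The hexagon identities and the naturality of the braiding give
\begin{align*}
(c_{V,V'}\otimes1)(1\otimes i_{V'})&=(1\otimes c_{V,V'^*}^{-1})(i_{V'}\otimes1),\\
(1\otimes c_{V^*,V'^*})(i_V\otimes1)&=(c_{V,V'^*}^{-1}\otimes1)(1\otimes i_V).
\end{align*}
It follows that
$$ (c_{V,V'}\otimes1)\,I_{V,V'}
=(1\otimes c^{-1}_{V,V'^*}\otimes1)(i_{V'}\otimes i_V)
=(1\otimes c_{V^*,V'^*})\,I_{V',V}. $$
Since $(S\otimes S)t=t$, the map $c_{V^*,V'^*}$ is the transpose of $c_{V,V'}$.
By Lemma \ref{Nest}, the last equation therefore says $c\circ\N=\N\circ c$.
Thus $\N=\N_{21}$.

Next we compute $(1\otimes E_{V,V'})(I_{V,V'}\otimes1)$ in two ways. By the
definitions of $I,E$, it is the tensor product of the maps \eqref{Zigzag} for
$V$ and for $V'$. By Lemma \ref{Nest}, it is the map \eqref{Zigzag} for
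$V\otimes V'$, composed with $\N$ and $\N_{21}$. Hence
$$ \kappa\otimes\kappa=\N\,\Delta(\kappa)\,\N_{21}=\N^2\,\Delta(\kappa). $$
By Proposition \ref{Square}, the elements $\N$ and
$\Delta(\om)(\om\otimes\om)^{-1}$ have the same square. Both are $1$ modulo
$\hbar$, so both are given by the binomial series for the square root.
\end{proof}

\section{The Duflo map}
We return to the double $\dd$ of the Poisson--Lie group $K$. Let $L_J$ be the
image of the algebra $L\hb\in\ca{C}$ under the monoidal functor $F$. This is
the space $L\hb$, with the associative product
$$ a\cdot b=m\big(J(a\otimes b)\big). $$
It is a module algebra over $U_\hbar(\dd)$. From $m\circ c=m$ and the formula
for $R$ we obtain
\begin{equation}\label{Commute}
a\cdot b=(R^2b)\cdot(R^1a).
\end{equation}
The algebras $L_J$ and $\Oh(K)$ are obtained from $M_-$ by applying $F$ and
dualizing, in the two possible orders. The Duflo element measures the
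difference.

\begin{definition}
Let $u=S(J^1)J^2$. The \emph{Duflo map} $\on{Duf}:L\hb\to L\hb$ is the action
of $u\,\om\in U(\dd)\hb$.
\end{definition}
It is a formal series of differential operators, equal to the identity modulo
$\hbar$.

\begin{proposition}\label{Iso}
The Duflo map is an algebra isomorphism $L_J\to\Oh(K)$.
\end{proposition}
\begin{proof}
For a finite-dimensional module $V$, the pairing
$F(e_V)\circ J:F(V^*)\otimes F(V)\to\R\hb$ is given by
$\phi\otimes v\mapsto\langle\phi,uv\rangle$. Since $F$ is monoidal, the map
$$ F(E_{V,V'})\circ J_{12,34}\circ(J\otimes J) $$
takes $\phi'\otimes\phi\otimes v\otimes v'$ to
$\langle\phi,uv\rangle\langle\phi',uv'\rangle$. By Lemma \ref{Nest} and the
symmetry of $\N$, its value is also
$$ \big\langle J(\phi'\otimes\phi),\ \Delta(u)\,\N J(v\otimes v')\big\rangle
=\big\langle\phi'\otimes\phi,\ \bar J\,\Delta(u)\,\N J(v\otimes v')\big\rangle. $$
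Hence $\bar J\,\Delta(u)\,\N J=u\otimes u$. Substituting Theorem
\ref{Doubling}, and using that $\om$ is central, we find
$$ \bar J^{-1}\,(u\om\otimes u\om)=\Delta(u\om)\,J. $$
Apply both sides to $a\otimes b$, and then apply $m$. The result is
$\on{Duf}(a)\star\on{Duf}(b)=\on{Duf}(a\cdot b)$.
\end{proof}

\begin{theorem}\label{Center}
The Duflo map restricts to an isomorphism of algebras
$$ \on{Duf}:\ \on{Cas}(K)\hb\to Z(\Oh(K)), $$
where $\on{Cas}(K)$ carries the pointwise product.
\end{theorem}
\begin{proof}
By Lemma \ref{Invariants}, the product of $L_J$ is the pointwise product on
$L^\lf\hb$. The second leg of $R$ lies in $U_\hbar(\lf)$, so the same Lemma and
\eqref{Commute} show that $L^\lf\hb$ is central in $L_J$.

Conversely, let $z=z_0+\hbar z_1+\ldots$ be central. The commutator in $L_J$ is
$\hbar\{\cdot,\cdot\}+O(\hbar^2)$, so $z_0$ is a Casimir function. Then
$(z-z_0)/\hbar$ is central, and by induction all $z_k$ are Casimir functions.
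Thus $Z(L_J)=\on{Cas}(K)\hb$, and we conclude by Proposition \ref{Iso}.
\end{proof}

\section{Ring structure in cohomology}
For a star product algebra $A$ on $K$, let $D(A)$ be the complex of Hochschild
cochains that are formal series of polydifferential operators. Its cohomology
$HH(A)$ is a graded algebra under the cup product.

\begin{theorem}\label{Hochschild}
There is a homomorphism of graded $\R\hb$-algebras
$$ H_\pi(K)\hb\to HH(\Oh(K)), $$
equal to the Duflo map in degree zero, which becomes an isomorphism after
inverting $\hbar$.
\end{theorem}

By Proposition \ref{Iso} we may replace $\Oh(K)$ with $L_J$. We will factor the
map through the cohomology of the Hopf algebra $H=U_\hbar(\lf)$.

\subsection{Cohomology of $U_\hbar(\lf)$}
Write $\Delta_\hbar(y)=y'\otimes y''$. Let $C(H,L_J)$ be the complex of
multilinear maps $f:H^n\to L_J$ that vanish when one of the arguments is $1$.
Its differential and product are
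\begin{align*}
(\partial f)(y_1,\ldots,y_{n+1})&=y_1f(y_2,\ldots,y_{n+1})
+\sum_{i=1}^n(-1)^if(\ldots,y_iy_{i+1},\ldots)\\
&\qquad+(-1)^{n+1}f(y_1,\ldots,y_n)\,\eps(y_{n+1}),\\
(f\cup g)(y_1,\ldots,y_{p+q})&=f(y_1',\ldots,y_p')\cdot
\big(y_1''\cdots y_p''\;g(y_{p+1},\ldots,y_{p+q})\big).
\end{align*}
We have $C(H,L_J)=\on{Hom}_\dd(P,L\hb)$ and
$C(\lf,L)\hb=\on{Hom}_\dd(P^0,L\hb)$, where
$$ P_n=U(\dd)\hb\otimes(H/\R\hb)^{\otimes n},\qquad
P^0_n=(U(\dd)\otimes\wedge^n\lf)\hb $$
carry the bar differential and the Chevalley--Eilenberg differential. By Lemma
\ref{Invariants}, both complexes are augmented by $y\mapsto y1_-\in M_-$. In
Appendix \ref{App} we check that they are resolutions of $M_-$, and choose a
homotopy equivalence $\sigma:P\to P^0$ over $M_-$.

\begin{proposition}\label{Cup}
The map $\sigma^*$ induces an isomorphism of graded algebras from
$H(\lf,L)\hb$ to the cohomology of $C(H,L_J)$.
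\end{proposition}
\begin{proof}
Let $\tau:P\to P\otimes P$ be the Alexander--Whitney map,
$$ \tau(y_0[y_1|\ldots|y_n])=\sum_p\ y_0'[y_1'|\ldots|y_p']\otimes
y_0''y_1''\cdots y_p''[y_{p+1}|\ldots|y_n]. $$
Since cochains are $\dd$-linear,
$$ f\cup g=m\circ J\circ(f\otimes g)\circ\tau=m\circ(f\otimes g)\circ J\tau. $$
The chain map $\tau$ is equivariant for the coproduct $\Delta_\hbar$, hence
$J\tau$ is equivariant for $\Delta$. It covers the map
$1_-\mapsto J(1_-\otimes1_-)$, which is $\Delta_-$ by Lemma \ref{Invariants}.
Let $\tau^0:P^0\to P^0\otimes P^0$ be the diagonal that defines the wedge
product. Then
$$ (\sigma\otimes\sigma)\circ J\tau,\qquad \tau^0\circ\sigma $$
are two $\dd$-linear chain maps $P\to P^0\otimes P^0$ covering $\Delta_-$. By
Lemma \ref{Resolution} they are chain homotopic. Thus $\sigma^*$ is
multiplicative in cohomology.
\end{proof}

\subsection{Passage to Hochschild cochains}
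For $a\in L_J$ write $a^{(0)}\otimes a^{(1)}=R^1a\otimes R^2\in L_J\otimes H$.
The following map is of the kind familiar from Hopf--Galois theory \cite{St}:
$$ \Psi:C(H,L_J)\to D(L_J),\qquad
\Psi(f)(a_1,\ldots,a_n)=f(a_1^{(1)},\ldots,a_n^{(1)})\cdot a_1^{(0)}\cdots a_n^{(0)}. $$
To each order in $\hbar$ the tensor $R$ is a finite sum, so $\Psi(f)$ is indeed
a series of polydifferential operators.

\begin{lemma}\label{Psi}
$\Psi$ is a homomorphism of differential graded algebras.
\end{lemma}
\begin{proof}
Equation \eqref{Commute} and the identities
$(\Delta_\hbar\otimes1)R=R_{13}R_{23}$,
$(1\otimes\Delta_\hbar)R=R_{13}R_{12}$ read
\begin{align}
a\cdot b&=(a^{(1)}b)\cdot a^{(0)},\label{R1}\\
(a\cdot b)^{(0)}\otimes(a\cdot b)^{(1)}&=a^{(0)}\cdot b^{(0)}\otimes a^{(1)}b^{(1)},\label{R2}\\
a^{(0)(0)}\otimes a^{(1)}\otimes a^{(0)(1)}&=a^{(0)}\otimes\Delta_\hbar(a^{(1)}).\label{R3}
\end{align}
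The first term in the Hochschild differential of $\Psi(f)$ matches the first
term of $\Psi(\partial f)$ by \eqref{R1}. The inner terms match by \eqref{R2},
and the last terms by $(1\otimes\eps)R=1$.

In the product $\Psi(f)(a_1,\ldots,a_p)\cdot\Psi(g)(a_{p+1},\ldots,a_{p+q})$,
use \eqref{R1} and \eqref{R2} to move $a_1^{(0)}\cdots a_p^{(0)}$ to the right
of the value of $g$. This value is then acted on by
$a_1^{(0)(1)}\cdots a_p^{(0)(1)}$. By \eqref{R3} the result is
$\Psi(f\cup g)(a_1,\ldots,a_{p+q})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Hochschild}]
By Proposition \ref{Cup} and Lemma \ref{Psi}, the map $\Psi\circ\sigma^*$
induces a homomorphism of graded algebras $H_\pi(K)\hb\to HH(L_J)$. In degree
zero it is the inclusion of the Casimir functions.

Since $R=1\otimes1+\hbar\,e_i\otimes e^i+O(\hbar^2)$, and since cochains vanish
on the argument $1$, the map $\Psi$ is divisible by $\hbar^n$ in degree $n$.
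Put $\Psi'=\hbar^{-n}\Psi\circ\sigma^*$ in degree $n$. This is a chain map to
$D(L_J)$ from $C(\lf,L)\hb$, equipped with $\hbar$ times the usual
differential. Modulo $\hbar$,
$$ \Psi'(f)(a_1,\ldots,a_n)=(\sigma^*f)(e^{i_1},\ldots,e^{i_n})\,
(e_{i_1}a_1)\cdots(e_{i_n}a_n). $$
By Lemma \ref{Resolution}(b), the skew-symmetrization of this operator is the
$n$-vector field with components $f(e^{i_1},\ldots,e^{i_n})$ in the frame
$e_i$. The Hochschild--Kostant--Rosenberg theorem, in the form due to Vey
\cite{Ve}, states that skew-symmetrization identifies the polydifferential
Hochschild cohomology of $C^\infty(K)$ with the space of multi-vector fields.
Hence $\Psi'$ is a quasi-isomorphism modulo $\hbar$.

The mapping cone of $\Psi'$ is complete and torsion free, and is acyclic modulo
$\hbar$. It is therefore acyclic, and $\Psi'$ is a quasi-isomorphism. It
follows that $\Psi\circ\sigma^*$ is a quasi-isomorphism after inverting
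$\hbar$.
\end{proof}

\begin{remark}
The proof also determines the torsion. As a module, $HH(\Oh(K))$ is the
cohomology of the Poisson complex with differential $\hbar[\pi,\cdot]$. In
particular, inverting $\hbar$ cannot be avoided unless $\pi=0$.
\end{remark}

\section{The Duflo map in the Li-Bland--\v{S}evera model}
A second quantization of $K$ as a Hopf algebra was constructed in \cite{LS}. We
recall its product. In this section $L^{\otimes n}$ stands for
$C^\infty(K^n)\hb$. The object $B=L\otimes L$ is an algebra in $\ca{C}$, with
product
$$ \mu=(m\otimes m)(1\otimes c\otimes1). $$
Since $t$ annihilates tensor products of $\kk$-invariant vectors, $\mu$
restricts to an associative product $*$ on $B^\kk$. Restriction to
$\{e\}\times K$ identifies $B^\kk$ with $C^\infty(K)\hb$.

\begin{theorem}\label{Second}
The center of $(C^\infty(K)\hb,*)$ is the subspace $\on{Cas}(K)\hb$. For
Casimir functions $a,b$,
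$$ \om(a)*\om(b)=\om(ab). $$
In particular, the product on the center is the same for all even associators.
\end{theorem}
\begin{proof}
Let $X,Y$ denote the actions of $\dd$ on the two factors of $B$, and $Z=X+Y$.
Then $a*b=ab+\frac\hbar2\,Y(E_\alpha)a\;X(E^\alpha)b+O(\hbar^2)$. The
expression $T(E_\alpha)a\;T(E^\alpha)b$ vanishes for $T=X,Y$ because
$m\circ t=0$. For $a,b\in B^\kk$ it also vanishes for $T=Z$. Therefore
$$ a*b-b*a=\hbar\,Y(e_i)a\;Z(e^i)b+O(\hbar^2). $$
On $\{e\}\times K$ the coefficient of $\hbar$ is the bracket \eqref{Bracket}.
Since the $Y(e_i)a$ can be prescribed at any point, the Casimir functions
correspond to the elements of $B^\dd$.

Let $a\in B^\dd$, viewed as a morphism $1\to L\otimes L$. Using $m=m\circ c$,
the hexagon identities and naturality, we compute
\begin{align*}
\mu\circ(a\otimes1_B)&=(m\otimes m)(c_{L\otimes L,L}\otimes1)(a\otimes1\otimes1)
=(m\otimes m)(1\otimes a\otimes1),\\
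\mu\circ(1_B\otimes a)&=(m\otimes m)(1\otimes c_{L,L\otimes L})(1\otimes1\otimes a)
=(m\otimes m)(1\otimes a\otimes1).
\end{align*}
Thus $a$ is central. As in the proof of Theorem \ref{Center}, it follows that
$B^\dd$ is the whole center. If $b$ is invariant as well, Lemma \ref{Nest} and
Theorem \ref{Doubling} give
$$ a*b=(m\otimes m)\,\N_{12}(b_{14}a_{23})
=X(\om)\big(X(\om)^{-1}a\ \,X(\om)^{-1}b\big). $$
Finally, on invariants we have $X(\om)=Y(S(\om))=Y(\om)$, and $Y(\om)$ commutes
with restriction to $\{e\}\times K$.
\end{proof}

We finish by evaluating the Duflo element in two cases.

\begin{example}[Linear Poisson structures]
Let $K=\g^*$, so that $\dd=\g\ltimes\g^*$. The operator $\on{ad}_{(x,\xi)}$ is
block triangular, with diagonal blocks $\on{ad}_x$ and $-\on{ad}_x^*$. Hence
$j(x,\xi)=j_\g(x)^2$, and $j_\hbar^{1/4}$ lies in $S(\g^*)\hb$. On this
subalgebra $\Q$ is the identity. Since $\g^*$ acts on $K$ by translations,
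$$ \om=j_\g^{1/2}(\hbar\partial). $$
The fourth root for the double has become Duflo's square root.
\end{example}

\begin{example}[The dual of a simple group]
Let $G$ be a split simple group, and $K$ its dual for the standard Poisson
structure. Then $\dd=\g\oplus\g$, with $\lf$ the diagonal. There is an
equivariant local diffeomorphism $K\to G$, and the characters $\chi_\lambda$ of
the irreducible representations $V_\lambda$ pull back to Casimir functions. For
$p\in S(\g)^\g$ the element $\Q(p)$ acts on $V_\lambda$ as $p(\lambda+\rho)$.
Since $\chi_\lambda$ is a matrix coefficient,
$$ \om(\chi_\lambda)
=\frac{j_\g^{1/2}(\hbar(\lambda+\rho))}{j_\g^{1/2}(\hbar\rho)}\,\chi_\lambda
=\frac{\dim_qV_\lambda}{\dim V_\lambda}\,\chi_\lambda, $$
where the quantum dimension is
$$ \dim_qV_\lambda=\prod_{\alpha>0}
\frac{\sinh(\hbar(\lambda+\rho,\alpha)/2)}{\sinh(\hbar(\rho,\alpha)/2)}. $$
By Theorem \ref{Second}, these rescaled characters multiply under $*$ according
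to the tensor product rule of $G$.
\end{example}

\begin{appendix}
\section{The resolutions $P$ and $P^0$}\label{App}
Modulo $\hbar$, the complexes $P$ and $P^0$ are induced from the normalized bar
resolution and the Chevalley--Eilenberg resolution of the trivial
$U(\lf)$-module. Let $\alpha:P^0/\hbar P^0\to P/\hbar P$ be the
skew-symmetrization map, which is a chain map \cite[Chapter XIII]{CE}.

\begin{lemma}\label{Resolution}
\begin{enumerate}
\item[(a)] The augmented complexes $P\to M_-$ and $P^0\to M_-$ are contractible
over $\R\hb$. Let $P'\to M'$ be any augmented complex of $\dd$-modules that is
contractible over $\R\hb$, for instance $P^0\otimes P^0\to M_-\otimes M_-$.
Then every morphism $M_-\to M'$ lifts to $\dd$-linear chain maps $P\to P'$ and
$P^0\to P'$, unique up to $\dd$-linear homotopy.
\item[(b)] There is a homotopy equivalence $\sigma:P\to P^0$ over $M_-$ such
that $\sigma\circ\alpha=\on{Id}$ modulo $\hbar$.
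\end{enumerate}
\end{lemma}
\begin{proof}
(a) By the Poincar\'e--Birkhoff--Witt theorem, both augmented complexes are
exact modulo $\hbar$. Lift a contracting homotopy to an $\R\hb$-linear map $s$.
Then $\partial s+s\partial$ is an invertible chain map, so the complexes are
contractible. Their terms $P_n,P_n^0$ are of the form $(U(\dd)\otimes E)\hb$.
Lifts and homotopies are therefore constructed on the generators $E$, by
induction on the degree, using the contraction of $P'$.

(b) In each degree $\alpha$ is injective, with free cokernel. The cokernel is
an acyclic complex of free $U(\dd)$-modules, bounded below, and hence is
contractible. Thus $\alpha$ has a left inverse $\sigma_0$ which is a chain map.
Take any lift $\sigma:P\to P^0$ of the identity of $M_-$. It is a homotopy
equivalence by (a), and its reduction modulo $\hbar$ is homotopic to
$\sigma_0$. Lift this homotopy to a $\dd$-linear map $s:P_n\to P^0_{n+1}$, and
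replace $\sigma$ by $\sigma+\partial s+s\partial$.
\end{proof}
\end{appendix}

\begin{thebibliography}{99}
\bibitem{AM1} A. Alekseev and E. Meinrenken, \emph{The non-commutative Weil
algebra}, Invent. Math. 139 (2000), 135--172.
\bibitem{AM2} A. Alekseev and E. Meinrenken, \emph{Lie theory and the
Chern--Weil homomorphism}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005), 303--338.
\bibitem{AT} A. Alekseev and C. Torossian, \emph{The Kashiwara--Vergne
conjecture and Drinfeld's associators}, Ann. of Math. 175 (2012), 415--463.
\bibitem{BLT} D. Bar-Natan, T. T. Q. Le and D. P. Thurston, \emph{Two
applications of elementary knot theory to Lie algebras and Vassiliev
invariants}, Geom. Topol. 7 (2003), 1--31.
\bibitem{CE} H. Cartan and S. Eilenberg, \emph{Homological algebra}, Princeton
University Press, 1956.
\bibitem{Di} J. Dixmier, \emph{Enveloping algebras}, North-Holland, 1977.
\bibitem{Dr3} V. Drinfeld, \emph{On almost cocommutative Hopf algebras},
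Leningrad Math. J. 1 (1990), 321--342.
\bibitem{Dr1} V. Drinfeld, \emph{Quasi-Hopf algebras}, Leningrad Math. J. 1
(1990), 1419--1457.
\bibitem{Dr2} V. Drinfeld, \emph{On quasitriangular quasi-Hopf algebras and a
group closely connected with $\on{Gal}(\bar{\mathbb{Q}}/\mathbb{Q})$},
Leningrad Math. J. 2 (1991), 829--860.
\bibitem{Du} M. Duflo, \emph{Op\'erateurs diff\'erentiels bi-invariants sur un
groupe de Lie}, Ann. Sci. \'Ecole Norm. Sup. 10 (1977), 265--288.
\bibitem{EH} B. Enriquez and G. Halbout, \emph{Coboundary Lie bialgebras and
commutative subalgebras of universal enveloping algebras}, Pacific J. Math. 229
(2007), 161--184.
\bibitem{EK} P. Etingof and D. Kazhdan, \emph{Quantization of Lie bialgebras,
I}, Selecta Math. 2 (1996), 1--41.
\bibitem{EK2} P. Etingof and D. Kazhdan, \emph{Quantization of Poisson
algebraic groups and Poisson homogeneous spaces}, in: Sym\'etries quantiques
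(Les Houches, 1995), North-Holland, 1998, 935--946.
\bibitem{FT} P. Feng and B. Tsygan, \emph{Hochschild and cyclic homology of
quantum groups}, Comm. Math. Phys. 140 (1991), 481--521.
\bibitem{Ko} M. Kontsevich, \emph{Deformation quantization of Poisson
manifolds}, Lett. Math. Phys. 66 (2003), 157--216.
\bibitem{LM} T. T. Q. Le and J. Murakami, \emph{Parallel version of the
universal Vassiliev--Kontsevich invariant}, J. Pure Appl. Algebra 121 (1997),
271--291.
\bibitem{LS} D. Li-Bland and P. \v{S}evera, \emph{On deformation quantization
of Poisson--Lie groups and moduli spaces of flat connections}, Int. Math. Res.
Not. (2015), 6734--6751.
\bibitem{Lu} J.-H. Lu, \emph{Poisson homogeneous spaces and Lie algebroids
associated to Poisson actions}, Duke Math. J. 86 (1997), 261--304.
\bibitem{LW} J.-H. Lu and A. Weinstein, \emph{Poisson Lie groups, dressing
transformations, and Bruhat decompositions}, J. Differential Geom. 31 (1990),
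501--526.
\bibitem{MT} D. Manchon and C. Torossian, \emph{Cohomologie tangente et
cup-produit pour la quantification de Kontsevich}, Ann. Math. Blaise Pascal 10
(2003), 75--106.
\bibitem{PT} M. Pevzner and C. Torossian, \emph{Isomorphisme de Duflo et la
cohomologie tangentielle}, J. Geom. Phys. 51 (2004), 486--505.
\bibitem{RS} N. Reshetikhin and M. Semenov-Tian-Shansky, \emph{Quantum
$R$-matrices and factorization problems}, J. Geom. Phys. 5 (1988), 533--550.
\bibitem{St} D. \c{S}tefan, \emph{Hochschild cohomology on Hopf Galois
extensions}, J. Pure Appl. Algebra 103 (1995), 221--233.
\bibitem{Ve} J. Vey, \emph{D\'eformation du crochet de Poisson sur une
vari\'et\'e symplectique}, Comment. Math. Helv. 50 (1975), 421--454.
\end{thebibliography}

\end{document}
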